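\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}

\begin{document}
\begin{center}
{\Large \bf The Kuramoto-Sivashinsky PDE without forcing: universal attractors and extensive chaos}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Kuramoto-Sivashinsky PDE, with constant coefficients and no external force, reproduces every smooth flow on a closed manifold, up to an arbitrarily small error, on an attracting invariant manifold. Only the viscosity and the spatial domain are chosen. The domain can be a flat torus with odd and periodic boundary conditions, a finite covering of any given closed surface of genus at least two, or a smooth bounded domain in $\R^3$ with Neumann conditions. In particular, the equation has strange attractors. We also construct domains in $\R^3$, made of $N$ identical cells, on which the topological entropy is at least proportional to $N$. The proofs are analytic and they are based on high order resonances between marginally unstable modes.
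\end{abstract}

\section{Introduction}

This paper addresses two questions about chaos in the Kuramoto-Sivashinsky (KS) equation \cite{KT,S}. The first is whether the chaos can be \emph{attracting}, so that it is seen from an open set of initial conditions. The second is whether it can be \emph{extensive}, with entropy proportional to the volume of the domain. We study the equation in the form
\begin{equation}\label{eq:KS}
h_t=-\nu\Delta^2h-\Delta h+|\nabla h|^2,\qquad \nu>0 .
\end{equation}
Adding a constant to a solution gives a solution, so the dynamics is considered modulo constants. In dimension one, $u=h_x$ solves $u_t=-\nu u_{xxxx}-u_{xx}+(u^2)_x$, and $u$ is odd when $h$ is even.

Our starting point is a computer-assisted result of Wilczak and Zgliczy\'nski.

\begin{theorem}\cite{WZ1,WZ2}\label{thm:WZ}
For odd $2\pi$-periodic $u$ and $\nu=0.1212$ there is a compact invariant set with symbolic dynamics built on two periodic orbits. It contains infinitely many homoclinic and heteroclinic orbits to these two orbits.
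\end{theorem}

Theorem~\ref{thm:WZ} was motivated by a numerically observed chaotic attractor, but the set it provides is not known to attract. Periodic extension to larger domains gives no growth of the entropy either. We answer both questions positively when the shape of the domain may be chosen. For the first one we prove much more: no finite-dimensional dynamics is excluded.

\begin{definition}
A \emph{target} $\T=(\M,V,g,r,\eta)$ consists of a closed manifold $\M$, a smooth vector field $V$ and a smooth function $g>0$ on $\M$, an integer $r\geq1$ and $\eta>0$. Equation (\ref{eq:KS}) \emph{realizes} $\T$ if there is a $C^{r+1}$ embedding of $\M$ into the phase space with the following properties.
\begin{description}
\item[R1:] The image is invariant. The vector field induced on $\M$ is $aV'$, where $a>0$ and $\|V'-V\|_{C^r}<\eta$.
\item[R2:] The linearized equation contracts the normal bundle of the image exponentially. Every solution starting near the image is global and converges exponentially to a solution on it.
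\item[R3:] On the image, the spatial mean of $h$ grows at the rate $b_0+b_1g'$, where $b_0\in\R$, $b_1>0$ and $\|g'-g\|_{C^r}<\eta$.
\end{description}
\end{definition}

\begin{theorem}\label{thm:univ}
Every target is realized by (\ref{eq:KS}), for a suitable $\nu$, in each of the following settings:
\begin{enumerate}
\item on some flat torus, in the class of even functions $h$;
\item on some finite covering of $S_0$, where $S_0$ is any given closed Riemannian surface of genus at least two;
\item in some smooth bounded domain $\Omega\subset\R^3$, with $\partial_nh=\partial_n\Delta h=0$ on $\partial\Omega$.
\end{enumerate}
In the second setting $S_0$ may also be a closed hyperbolic $3$-manifold, or a finite connected metric graph with at least two independent cycles and Kirchhoff conditions at the vertices.
\end{theorem}

In the first setting the dimension of the torus depends on $\T$, and the phase space consists of even functions with $\sum(1+|k|)|h_k|<\infty$. In the other two settings the space dimension is at most three, the phase space is $H^1$, and no symmetry is imposed.

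Take for $V$ the suspension of Smale's solenoid, the geodesic flow of a closed hyperbolic manifold, or a geometric Lorenz flow, and let $r=2$. The corresponding attractors persist under small perturbations \cite{HPS,GW}, and hyperbolic attractors carry SRB measures \cite{BR}. This gives the following.

\begin{corollary}
In each setting of Theorem~\ref{thm:univ} there are domains on which (\ref{eq:KS}) has a geometric Lorenz attractor. There are also domains on which it has a transitive uniformly hyperbolic chaotic attractor, of arbitrarily large dimension. The latter carries an SRB measure of the flow on the invariant manifold, and any two of its periodic orbits are joined by infinitely many connecting orbits.
\end{corollary}

Property \textbf{R3} is what leads to extensive chaos.

\begin{theorem}\label{thm:ext}
There are $\nu,c>0$ and smooth bounded connected domains $\Omega_N\subset\R^3$, $N\geq1$, with the following properties. The domain $\Omega_N$ consists of $N$ translates of one fixed cell, joined in a row by translates of one fixed neck. Equation (\ref{eq:KS}) in $\Omega_N$, with $\partial_nh=\partial_n\Delta h=0$, has a compact forward invariant set with topological entropy at least $cN$.
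\end{theorem}

We stress what is not proved. Our domains have high dimension or complicated topology, and the realized dynamics is slow. On the circle and on the line, the existence of a strange attractor and the extensivity of the entropy are not decided here. The set in Theorem~\ref{thm:ext} is not claimed to be attracting.

To make a centre manifold attracting, we must work at the \emph{first} instability of the flat state. There the cubic amplitude equations of our marginal modes form a gradient system, so they show no chaos. We use most of these modes only as steady pumps. Long resonance relations through the pumps couple the few remaining modes linearly. The main observation is that such couplings are not reciprocal, and that two relations for each pair of modes produce an arbitrary coupling matrix. This works on tori of high dimension. The result is then brought down to low dimension, because large abelian coverings of a surface homogenize to such tori.

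Let us place these results among earlier ones, from which several tools are borrowed.
\begin{itemize}
\item Realization of vector fields in parabolic equations was developed by Pol\'a\v cik \cite{P}, Dancer and Pol\'a\v cik \cite{DP} and Vakulenko \cite{V}. There the nonlinearity or the coefficients are adjusted to the target. Lemma~\ref{lem:net} below is a variant of the neural network argument of \cite{V}.
\item Tao \cite{T} and Torres de Lizaur \cite{TdL} proved universality of the Euler equations by choosing a Riemannian manifold of high dimension. For dissipative PDEs, computer-assisted proofs of chaos include \cite{WZ1,WZ2} and Cadiot's transverse homoclinic orbit for the forced Navier-Stokes equations \cite{C}.
\item Space-time chaos in weakly coupled systems goes back to Bunimovich and Sinai \cite{BS}. Turaev and Zelik \cite{TZ} proved it for a Ginzburg-Landau equation, controlling neutral drifts by the choice of symbols. We use this idea in the form of a blender \cite{BD}.
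\item Spectra and homogenization on abelian coverings are studied in \cite{PS,CIS}.
\end{itemize}
We know of no earlier proof of a strange attractor, or of extensive entropy, for (\ref{eq:KS}) in any geometry.

The paper is organized as follows. Section~\ref{sec:tools} contains the geometric tools. In Section~\ref{sec:tori} we prove Theorem~\ref{thm:univ} for tori, in a form which is stable under perturbation. Section~\ref{sec:low} treats coverings and domains in $\R^3$, and Section~\ref{sec:chain} contains the proof of Theorem~\ref{thm:ext}. The coefficients of the amplitude equations are computed in the appendix.

\section{Geometric tools from dynamics - invariant manifolds and horizontal discs}\label{sec:tools}

\subsection{Attracting copies of a vector field}

\begin{definition}
Let $Z$ be a vector field and $\Phi$ a function on an open subset of $\R^n$. The pair $(Z,\Phi)$ \emph{carries} $\T$ if $Z$ has an attracting, $(r+1)$-normally hyperbolic, $C^{r+1}$ embedded copy of $\M$, on which \textbf{R1} holds and $\Phi=b_0+b_1g'$ as in \textbf{R3}.
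\end{definition}

We use two classical facts.
\begin{description}
\item[P1] \cite[Thm.~4.1]{HPS} Carrying $\T$ is an open property in the $C^{r+1}$ topology, and the copy of $\M$ attracts with asymptotic phase.
\item[P2] \cite{F} Consider $\dot y=f_1(x,y)+\dots$, $\dot x=\delta(f_2(x,y)+\dots)$ with smooth $f_1,f_2$. Suppose that $f_1$ vanishes on a smooth graph $y=y(x)$ over a closed ball, and that there the eigenvalues of $\partial_yf_1$ have negative real parts. If $\delta>0$ is small and the omitted terms are $C^{r+2}$-small, then there is an attracting slow manifold $C^{r+1}$-close to the graph.
\end{description}
Consequently, if $(f_2,\Phi)$ restricted to the graph carries $\T$, then so does the full system in \textbf{P2}.

In the next lemma $x^3$ is taken coordinate-wise.

\begin{lemma}\label{lem:net}
For every target $\T$ there are $n\geq2$ and a real $n\times n$ matrix $L$ such that $(Lx-x^3,|x|^2)$ carries $\T$.
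\end{lemma}
\textbf{Proof:}
Embed $\M$ in a ball of a Euclidean space. Extend $V$ to a field with strong contraction towards $\M$, and extend $g$ to a positive function.

Let $\phi$ be the inverse of $y\mapsto y+y^3$. It is smooth and it is not a polynomial. In any $C^s$ norm on the ball, the closed span of the functions $\phi(w\cdot x+b)$ contains their derivatives in $w$ at $w=0$, which are $x^\beta\phi^{(|\beta|)}(b)$. So it contains all polynomials (this argument is from \cite{LLPS}). Hence there are finitely many $\phi_l=\phi(w_l\cdot x+b_l)$, vectors $\xi_l$ and numbers $\xi'_l$ such that $\sum\xi_l\phi_l$ is as close to $V$, and $q=\sum\xi_l'\phi_l$ as close to $g^{3/2}$, as we wish in $C^{r+1}$. Consider
\begin{align*}
\dot x&=\delta\textstyle\sum\xi_ly_l-\delta^2x^3,& \dot y_l&=-y_l-y_l^3+w_l\cdot x+b_ly_0,\\
\dot y_0&=y_0-y_0^3,& \dot y_*&=-y_*-y_*^3+\varkappa^3\textstyle\sum\xi_l'y_l .
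\end{align*}
In the variables $(\delta x,y)$ this system has the required form. The graph $y_0=1$, $y_l=\phi_l$, $y_*=\phi(\varkappa^3q)$ satisfies the assumptions of \textbf{P2}. On this graph $\varkappa^{-2}|y|^2\to q^{2/3}$ in $C^{r+1}$ as $\varkappa\to\infty$. It remains to fix $\varkappa$ large and then $\delta$ small.
\qed

\subsection{Centre manifolds with uniform bounds}

Put $\Lambda=-\nu\Delta$ and rescale time by $\nu$. Then (\ref{eq:KS}) becomes
\begin{equation}\label{eq:abs}
\dot h=Ah+B(h,h),\qquad A=\Lambda-\Lambda^2,\qquad B(f_1,f_2)=\nu\nabla f_1\cdot\nabla f_2 .
\end{equation}
We consider it in Banach spaces $X\subset Y$. In every case the spectrum of $\Lambda$ will consist of the simple eigenvalue $0$, finitely many \emph{critical} eigenvalues close to $1$, and a part contained in $[1.3,\infty)$. Let $(\phi_i)_{i\in I}$ be a basis of the critical eigenspace and let $z_i$ be the corresponding spectral coordinates. Put $\phi_0=1$ and let $z_0$ be the mean. Let $A_c$ be the matrix of $A$ in the basis $(\phi_i)_{i\in I}$, and $P_s$ the spectral projection onto $[1.3,\infty)$.

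\begin{definition}
The equation satisfies \emph{condition} $\mathbf H(K)$ if $e^{tA}P_s$ is $O(e^{-t/10})$ as an operator on $X$, and each of
\[
\|B\|_{X\times X\to Y},\qquad \|\phi_i\|_X,\qquad \|z_i\|_{Y^*},\qquad \int_0^\infty e^{t/10}\|e^{tA}P_s\|_{Y\to X}\,dt
\]
is at most $K$.
\end{definition}

The following is the centre manifold theorem \cite{He,CL,VI}. The constants in its Lyapunov-Perron proof depend only on the quantities listed above.

\begin{theorem}\label{thm:cm}
Given $K$, $|I|$ and $p$, there are $\mu_0,\rho_0,K_1>0$ with the following property. If $\mathbf H(K)$ holds and $\|A_c\|\leq\mu_0$, then (\ref{eq:abs}), modulo constants, has a locally invariant $C^p$ manifold
\[
h=\textstyle\sum_{i\in I}z_i\phi_i+\Psi(z),\qquad |z|<\rho_0,\qquad \Psi=P_s\Psi=O(|z|^2).
\]
It is normally contracting and it attracts with asymptotic phase. On it $\dot z_i=F_i(z)$ for $i\in I\cup\{0\}$, and $\|F\|_{C^p}\leq K_1$.
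\end{theorem}

The Taylor coefficients of $\Psi$ and $F$ at $0$ are unique. They are found recursively from
\begin{equation}\label{eq:hom}
D\Psi\cdot F=A\Psi+P_sB(h,h),\qquad F_i=(A_cz)_i+z_i(B(h,h)).
\end{equation}
At each step one solves $D\Psi\cdot A_cz-A\Psi=f$ by $\Psi(z)=\int_0^\infty e^{tA}f(e^{-tA_c}z)\,dt$. So these coefficients depend uniformly continuously on $A_c$, $B$, $\phi_i$, $z_i$ and $e^{tA}P_s$, in the norms of $\mathbf H(K)$.

If $((F_i)_{i\in I},F_0)$ carries $\T$, then by \textbf{P1} and Theorem~\ref{thm:cm} the PDE realizes $\T$.

\subsection{Horizontal discs}

The last tool produces orbits of a product of horseshoes in the presence of neutral variables. For $e=(e^1,e^2,e^3)\in\{\pm1\}^3$ fix disjoint intervals $J_e=[u_e-\frac1{10},u_e+\frac1{10}]\subset(-1,1)$. All products carry the maximum norm.

\begin{lemma}\label{lem:disc}
Let $\mathcal F$ be a $C^1$ map in the variables $(u_j,s_j,c_j,v_j)_{j=1}^N$. Assume it is defined for $u_j\in\bigcup_eJ_e$, $s_j\in[-1,1]$, $c_j\in[-2,2]^2$, and $v_j$ in a ball $\|v_j\|\leq\rho$ of a Banach space. Assume that, if $u_j\in J_{e_j}$, then
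\begin{equation}\label{eq:model}
u_j'=20(u_j-u_{e_j}),\qquad s_j'=s_j/20+u_{e_j},\qquad c_j'=c_j+(e_j^1,e_j^2)
\end{equation}
up to errors of $C^1$ norm at most $1/100$. Assume also that $\|v_j'\|\leq\rho$ and $\|Dv_j'\|\leq1$. Then there is a forward orbit of $\mathcal F$ along which the symbols $e_j^3$ take arbitrarily prescribed values, for all $j$ and all times.
\end{lemma}
\textbf{Proof:}
Call a \emph{disc} the graph of a $C^1$ map $u\mapsto(s,c,v)$ on $[-1,1]^N$, with values in the above ranges and with derivative of norm at most $1/10$. Given a disc, choose $e_j^1,e_j^2$ opposite to the signs of the two coordinates of $c_j$ at $u=0$. Choose $e^3_j$ as prescribed.

By the contraction principle, for every $\bar u\in[-1,1]^N$ the equation $u'=\bar u$ has exactly one solution on the part of the disc over $\prod J_{e_j}$. So the image of this part contains a graph over $[-1,1]^N$. Its slope is at most $1.01/19.99<1/10$. On it $|s'_j|\leq1$ and $|c_j'|\leq1+\frac1{10}+\frac1{100}$, so it is again a disc. Iterating, we get a decreasing sequence of nonempty compact subsets of the first disc. Any common point has the required orbit.
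\qed

\section{The KS equation on flat tori}\label{sec:tori}

\subsection{The equation in the Fourier basis}

Let $\nu=1$, and let $\Gamma$ be the lattice of frequencies of a flat torus. For even real $h=\sum h_ke^{ik\cdot x}$ we have $h_k=h_{-k}\in\R$ and
\begin{equation}\label{eq:four}
\dot h_k=\sigma(k)h_k-\sum_{k'+k''=k}(k'\cdot k'')\,h_{k'}h_{k''},\qquad \sigma(k)=|k|^2-|k|^4 .
\end{equation}
We use the norms $\|h\|_Y=\sum|h_k|$ and $\|h\|_X=\sum(1+|k|^2)^{1/2}|h_k|$. If the critical frequencies are $\pm k_i$, we take $\phi_i=2\cos(k_i\cdot x)$. Then $z_i=h_{k_i}$, the matrix $A_c$ is diagonal with entries $\mu_i=\sigma(k_i)$, and $\mathbf H(K)$ holds with an absolute constant $K$.

\subsection{Construction of the lattice}

Let $W=\{1,\dots,n\}$ and let $M$ be large. For every pair $\{a,b\}\subset W$ we introduce two \emph{cycles} $\gamma=\{a,b\}\cup P_\gamma$. Here the $P_\gamma$ are pairwise disjoint sets of $M$ new indices, called \emph{pumps}. Put $P=\bigcup P_\gamma$ and $I=W\cup P$. Let $m_\gamma\in\Z^I$ be the indicator function of $\gamma$, and let $\RR$ be the group generated by the $m_\gamma$. Define
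\[
\Gamma=\Z^I/\RR,
\]
and let $k_i$ be the class of the unit vector $\mathbf e_i$. Thus $\sum_{i\in\gamma}k_i=0$ for each cycle. The vectors $k_a$, $a\in W$, together with all but one of the pumps of each cycle, form a basis of $\Gamma$. A nonzero element of $\RR$ has at least $M+2$ nonzero coordinates. If it has an odd coordinate, then it has at least $M+2$ of them.

Every positive definite form $G$ on $\Gamma\otimes\R$ makes $\Gamma$ the frequency lattice of a flat torus. Let $\mathcal G$ be the affine space of all symmetric forms with $G(k_i,k_i)=1$ for $i\in I$. For $a\in\gamma\cap W$ let $C_a^\gamma$ be the coefficient of $\prod_{j\in\gamma\setminus\{a\}}z_j$ in $F_a$. By formula (\ref{eq:tree}) it is a rational function on $\mathcal G$. Below, the constants in $O(1/M)$ depend only on $n$.

\begin{lemma}\label{lem:lattice}
For large $M$ there is a positive definite $G_0\in\mathcal G$ such that
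\begin{enumerate}
\item $k_i\cdot k_j=O(1/M)$ for $i\neq j$;
\item $|k|^2>1.45$ for all $k\in\Gamma\setminus\{0,\pm k_i\}$;
\item $C_a^\gamma C_b^{\gamma'}-C_b^\gamma C_a^{\gamma'}\neq0$ for the two cycles $\gamma,\gamma'$ of every pair $\{a,b\}$.
\end{enumerate}
Moreover, the linear map $G\mapsto(G(k_i,k_i))_{i\in I}$ is onto $\R^I$.
\end{lemma}
\textbf{Proof:}
Identify $\Gamma\otimes\R$ with $\RR^\perp\subset\R^I$ by the orthogonal projection $\Pi$, and write $\langle\cdot,\cdot\rangle$ for the Euclidean product. The Gram matrix of the $m_\gamma$ is $M\,\mathrm{Id}+O(1)$. Hence $\langle k_i,k_j\rangle=\Pi_{ij}=\delta_{ij}+O(1/M)$.

Suppose that $x\in\Z^I$ and that $w=\Pi x$ satisfies $\langle w,w\rangle\leq3/2$. Write $x=w+\sum t_\gamma m_\gamma$. Subtracting an element of $\RR$, we may assume $|t_\gamma|\leq1/2$. Then $|w_j|\geq|t_\gamma|$ for $j\in P_\gamma$, so $Mt_\gamma^2\leq3/2$. Therefore $|x_i-w_i|=O(M^{-1/2})$ and, the $x_i$ being integers, $|w_i|\geq(1-O(M^{-1/2}))|x_i|$. It follows that $\sum x_i^2<2$, so $x=0$ or $x=\pm\mathbf e_i$.

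Since $|I|=O(M)$, the matrix $(\Pi_{ij}^2)$ is $\mathrm{Id}+O(1/M)$ as an operator on $\ell^\infty$. Consider the forms $G(v,v)=\langle v,v\rangle+\sum_l\lambda_l\langle k_l,v\rangle^2$. By a choice of $\lambda$ we can give $G(k_i,k_i)$ any values, and we get $G\in\mathcal G$ with $\lambda_l=O(1/M)$. Because $\sum_l\langle k_l,v\rangle^2=\langle v,v\rangle$, this $G$ differs from the Euclidean form by $O(1/M)$ in norm. So it satisfies the first two conditions, and so do all nearby forms in $\mathcal G$. By Lemma~\ref{lem:det} from the appendix, the third condition holds on a dense open subset of $\mathcal G$.
\qed

By the last statement there is a continuous family of forms $G(\mu)$, for small $\mu\in\R^I$, with $G(0)=G_0$ and $\sigma(k_i)=\mu_i$.

\subsection{The amplitude equations}

Let $F^\mu$ be the Taylor polynomial of degree $p-1$ of the reduced equations for the form $G(\mu)$. Its coefficients are continuous in $\mu$.

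Translations by half periods preserve even functions. They act by $z_i\mapsto\chi(k_i)z_i$, where $\chi$ is any homomorphism $\Gamma\to\{\pm1\}$. Hence a monomial $z^\alpha$ can occur in $F_i^\mu$ only if
\begin{equation}\label{eq:rule}
\alpha+\mathbf e_i\equiv\textstyle\sum_{\gamma\in\mathcal S}m_\gamma\pmod 2
\end{equation}
for some set $\mathcal S$ of cycles. Here $\mathbf e_0=0$. Separating the monomials with $\mathcal S=\emptyset$, we write
\[
F^\mu_i=z_i\bigl(\mu_i+T_i(z^2)\bigr)+S_i(z),\qquad F^\mu_0=T_0(z^2)+S_0(z),
\]
where $z^2=(z_l^2)_{l\in I}$ and $T_i(0)=0$.

At $\mu=0$ the linear part of $T_0$ is $2\sum z_l^2$. For $i\in I$ the linear part of $T_i$ is $\sum Q_{il}z_l^2$, with the symmetric matrix $Q$ given by (\ref{eq:Q}). By Lemma~\ref{lem:lattice},
\begin{equation}\label{eq:Qest}
Q_{ii}=-1/3,\qquad Q_{il}=O(M^{-2})\quad\text{for }i\neq l .
\end{equation}
In particular, the block $Q_{PP}$ is negative definite, and its inverse is bounded on $\ell^\infty$ uniformly in $M$.

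\subsection{Proof of Theorem~\ref{thm:univ} for tori}

We prove a statement which also covers all equations with nearly the same Taylor coefficients. The first part of Theorem~\ref{thm:univ} is its special case.

\begin{theorem}\label{thm:robust}
For every target $\T$ there are $\Gamma$, $G_0$ and $p$ with the following property. For every $K$ there are an arbitrarily small $\mu$ and a number $\theta>0$ such that every equation (\ref{eq:abs}) which satisfies $\mathbf H(K)$, and whose reduced equations have Taylor coefficients of order less than $p$ within $\theta$ of those of $F^\mu$, realizes $\T$.
\end{theorem}
\textbf{Proof:}
Take $n$ and $L$ from Lemma~\ref{lem:net}. By \textbf{P1} we can fix $M$ so large that the terms $O(1/M)$ below do not destroy the property of carrying $\T$. Take $\Gamma$ and $G_0$ from Lemma~\ref{lem:lattice}, and put $p=2M+r$.

For each pair $\{a,b\}$ solve the nonsingular system
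\[
C_a^\gamma\pi_\gamma+C_a^{\gamma'}\pi_{\gamma'}=L_{ab},\qquad C_b^\gamma\pi_\gamma+C_b^{\gamma'}\pi_{\gamma'}=L_{ba}.
\]
After an arbitrarily small change of $L$, all $\pi_\gamma$ are nonzero. Choose real numbers $\rho_j\neq0$, $j\in P$, with $\prod_{j\in P_\gamma}\rho_j=\pi_\gamma$.

For small $\e>0$ let $z_*$ be the point with coordinates $z_a=0$ and $z_j=\e\rho_j$. Since $T_i(z_*^2)=O(\e^2)$, Brouwer's theorem gives $\mu=O(\e^2)$ such that
\[
\mu_j+T_j(z_*^2)=0\quad(j\in P),\qquad \mu_a+T_a(z_*^2)=\e^ML_{aa}\quad(a\in W).
\]
Introduce the variables $x,y$, ranging in a large fixed ball, by
\[
z_a=\e^{M/2}x_a,\qquad z_j=\e\rho_j+\e^{M-1}y_j .
\]
Below, $o(1)$ refers to the $C^{r+2}$ norm in $(x,y)$ as $\e\to0$. For $i\in I$ we have
\[
T_i(z^2)-T_i(z_*^2)=\e^M(\ell_i+o(1)),\qquad \ell_i=\sum_{j\in P}2Q_{ij}\rho_jy_j+\sum_{b\in W}Q_{ib}x_b^2 .
\]

Next we estimate the $S_i$ by means of (\ref{eq:rule}). A monomial of $S_a$, $a\in W$, contains all pumps of the cycles in $\mathcal S$, and it has odd degree in the variables from $W$. So it is $O(\e^{3M/2+1})$, unless it equals $z_b\prod_{j\in P_\gamma}z_j$ for a cycle $\gamma$ through $a$ and $b$. By the choice of $\rho$,
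\[
S_a=\e^{3M/2}\bigl(\textstyle\sum_{b\neq a}L_{ab}x_b+o(1)\bigr).
\]
A monomial of $S_j$, $j\in P$, contains either at least $2M-1$ pumps, or at least $M-1$ pumps and two variables from $W$. So $S_j=O(\e^{2M-1})$. In the same way $S_0=O(\e^{2M})$.

Now take any equation as in the statement. By Theorem~\ref{thm:cm} its Taylor remainder is $O(\e^p)$ in $C^{r+2}$, with a constant that does not depend on the equation. If $\theta\leq\e^p$, then the difference between its Taylor polynomial and $F^\mu$ is also $O(\e^p)$. Since $p>3M/2$, we obtain
\begin{align*}
\dot y_j&=\e^2\bigl(\rho_j\ell_j+o(1)\bigr),\\
\dot x_a&=\e^M\bigl((Lx)_a+x_a\ell_a+o(1)\bigr),\\
F_0&=\mathrm{const}+2\e^M\bigl(|x|^2+\textstyle\sum_j2\rho_jy_j+o(1)\bigr).
\end{align*}
This is a system as in \textbf{P2}, with $\delta=\e^{M-2}$. The fast matrix $(2\rho_jQ_{jj'}\rho_{j'})$ is negative definite, and the critical graph is
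\[
(2\rho_jy_j)_{j\in P}=-Q_{PP}^{-1}Q_{PW}\,x^2 .
\]
By (\ref{eq:Qest}) each coordinate of the right-hand side is $O(M^{-2})$. So on the graph the slow field is $Lx-\frac13x^3+O(1/M)$, and the bracket in $F_0$ is $|x|^2+O(1/M)$. After the substitution $x\to\sqrt3\,x$ this pair carries $\T$. By \textbf{P2} the reduced equations carry $\T$ when $\e$ is small.
\qed

\begin{remark}
The data in $\mathbf H(K)$ depend continuously on $\nu$. So the conclusion of Theorem~\ref{thm:univ} holds on the same domain for an open interval of viscosities.
\end{remark}

\section{The KS equation in dimensions at most three}\label{sec:low}

Fix a target, take $\Gamma,G_0,p$ from Theorem~\ref{thm:robust}, and let $d$ be the rank of $\Gamma$. We construct equations which satisfy $\mathbf H(K)$ with $K$ \emph{independent of the small parameter $\mu$}, and whose Taylor coefficients converge to those of $F^\mu$. All integrals are taken with respect to normalized measures.

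\subsection{Finite coverings}

The only property of $S_0$ that we need is that a subgroup of finite index in $\pi_1(S_0)$ maps onto a free group of rank two. This is classical for surfaces and graphs. For hyperbolic $3$-manifolds it is a theorem of Agol \cite{A}.

There is then a finite covering $S_1$ of $S_0$ whose fundamental group maps onto a free group of rank $d+1$. A subgroup of index two in this free group has rank $2d+1$. It defines a double covering $S\to S_1$ with a free isometric involution $\jmath$. The $(-1)$-eigenspace of $\jmath^*$ on $H^1(S,\R)$ contains a rational subspace $E$ of dimension $d$. We represent its elements by harmonic $1$-forms, and equip $E$ with the product $\int_S\alpha\cdot\beta$. The forms in $E$ with periods in $2\pi\Z$ form a lattice $E_\Z$.

Identify $(\Gamma\otimes\R,G(\mu))$ isometrically with $E$. For small $\delta>0$ there are lattices $\Gamma_\delta\subset E$ with $\delta\Gamma_\delta\supset E_\Z$, and with bases converging to a basis of $\Gamma$. To get them, round a basis of the dual of $\delta\Gamma$ to points of the dual of $E_\Z$. We identify $\Gamma_\delta$ with $\Gamma$ through these bases.

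Let $\mathbb T$ and $\mathbb T_\delta$ be the quotients of $E^*$ with frequency lattices $E_\Z$ and $\delta\Gamma_\delta$. Integration of forms gives a map $\mathrm a\colon S\to\mathbb T$, which is onto on fundamental groups. After a translation, $\mathrm a\circ\jmath=-\mathrm a$. The set
\[
S_\delta=\{(q,x)\in S\times\mathbb T_\delta:\ x\text{ projects to }\mathrm a(q)\}
\]
is a connected finite covering of $S$, with the free involution $(q,x)\mapsto(\jmath q,-x)$. The quotient $\Sigma_\delta$ is a finite covering of $S_0$. We consider (\ref{eq:abs}) on $\Sigma_\delta$ with $\nu=\delta^{-2}$.

A function on $\Sigma_\delta$ is an invariant function on $S_\delta$. It has the form
\[
f=\textstyle\sum_kf_k(q)\,e^{i\delta k(x)},\qquad k\in\Gamma_\delta/\delta^{-1}E_\Z ,
\]
where we use shortest representatives $k$. On $f_k$ the differential acts as $D_{\delta k}$, where $D_\alpha=d+i\alpha$, and $\Lambda$ acts as $\delta^{-2}D_{\delta k}^*D_{\delta k}$. Put
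\begin{equation}\label{eq:norms}
\|f\|_Y=\sum_k\|f_k\|_{L^1(S)},\qquad \|f\|_X=\sum_k\|(1+\Lambda)^{1/2}f_k\|_{L^2(S)} .
\end{equation}
For fixed $\delta$ these norms are equivalent to those of $L^1(\Sigma_\delta)$ and $H^1(\Sigma_\delta)$.

\begin{lemma}\label{lem:cover}
There is $K$, depending only on $S$, such that for every small $\mu$ and all sufficiently small $\delta$ condition $\mathbf H(K)$ holds on $\Sigma_\delta$. As $\delta\to0$, the Taylor coefficients of order less than $p$ converge to those of $F^\mu$.
\end{lemma}
\textbf{Proof:}
Since $\alpha$ is harmonic, $D_\alpha^*D_\alpha=-\Delta-2i\alpha\cdot d+|\alpha|^2$. The spectrum of this operator depends continuously on $\alpha\in E/E_\Z$, and it contains $0$ only when $\alpha\in E_\Z$. The first order term annihilates constants. So for small $\alpha$ the lowest eigenvalue is simple and equals $\|\alpha\|^2+O(\|\alpha\|^3)$. Its eigenfunction with mean one is $\psi_\alpha=1+O(\|\alpha\|^2)$ in $H^2$, and the other eigenvalues are bounded away from zero.

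Hence $\Lambda$ has on $S_\delta$ the simple eigenvalue $0$, one eigenvalue tending to $|k_i|^2$ for each of the frequencies $\pm k_i$, and no other spectrum below $1.35$. Both complex conjugation and $\jmath$ change the sign of $\alpha$, so $\psi_\alpha\circ\jmath=\overline{\psi_\alpha}$. It follows that the functions $\phi_i=2\,\mathrm{Re}(\psi_{\delta k_i}e^{i\delta k_i(x)})$ form a basis of the critical eigenspace on $\Sigma_\delta$. The norms of $\phi_i$ and $z_i$ are bounded by an absolute constant, and $\|B\|\leq1$ by the Cauchy-Schwarz inequality.

As $\dim S\leq3$, the operators $(1+D_\alpha^*D_\alpha)^{-1}$ are uniformly bounded from $L^1$ to $L^2$. Since $\nu\geq1$, the same holds for $(1+\Lambda)^{-1}$ on each component $f_k$. The spectral theorem gives
\begin{equation}\label{eq:smooth}
\|e^{tA}P_s\|_{Y\to X}\leq C\sup_{\lambda\geq1.3}(1+\lambda)^{3/2}e^{t(\lambda-\lambda^2)}\leq C't^{-3/4}e^{-t/5}.
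\end{equation}
This proves $\mathbf H(K)$.

Write $f^\delta\rightsquigarrow c$, for a constant $c$, if $\|f^\delta-c\|_{L^2}+\delta^{-1}\|df^\delta\|_{L^2}\to0$. For fixed $k$ we have $\psi_{\delta k}\rightsquigarrow1$. The recursion (\ref{eq:hom}) involves finitely many frequencies and the following two operations.
\begin{itemize}
\item \emph{Products.} If $f_{k'}\rightsquigarrow c'$ and $f_{k''}\rightsquigarrow c''$, then $\delta^{-2}D_{\delta k'}f_{k'}\cdot D_{\delta k''}f_{k''}$ converges in $L^1(S)$. The limit has mean $-(k'\cdot k'')c'c''$.
\item \emph{Resolvents} $(\zeta-A)^{-1}P_s$ with small convergent $\zeta$. On the complement of $\psi_{\delta k}$ they have norm $O(\delta^4)$ from $L^1$ to $H^1$. So, if $f_k$ converges in $L^1$ to a function with mean $c$, then its image $\rightsquigarrow c/(\zeta-\sigma(k))$ for $k\notin\{0,\pm k_i\}$. For $k\in\{0,\pm k_i\}$ the image $\rightsquigarrow0$, and the corresponding coordinate $z_0$ or $z_i$ tends to $c$.
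\end{itemize}
The limits are exactly the operations in the recursion for (\ref{eq:four}). The claim follows by induction on the order.
\qed

Lemma~\ref{lem:cover} and Theorem~\ref{thm:robust} prove the second part of Theorem~\ref{thm:univ}.

\subsection{Domains in $\R^3$}

Let $S_0$ be an orientable surface of genus two. Then $\Sigma=\Sigma_\delta$ is orientable. Denote its metric by $\mathfrak g$.

First consider $\Sigma\times[0,1]$ with the metric $\mathfrak g_\tau=\mathfrak g+\tau^2dy^2$, $\tau\leq1$, and Neumann conditions. Use the norms (\ref{eq:norms}) with $S\times[0,1]$ in place of $S$. Modes that depend on $y$ have eigenvalues at least $\nu\pi^2$, and they increase as $\tau$ decreases. So the proof of Lemma~\ref{lem:cover} gives $\mathbf H(K)$ with $K$ independent of $\mu$, $\delta$ and $\tau$. The Taylor coefficients are those of $\Sigma$, because functions independent of $y$ form an invariant subspace. Apply Theorem~\ref{thm:robust} with the constant $2K$, and fix $\mu$ and $\delta$ so that these coefficients are within $\theta/2$ of those of $F^\mu$.

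By the Nash-Kuiper theorem \cite{Ku}, $\Sigma$ has a $C^1$ isometric embedding into $\R^3$. Smooth it, and let $\Omega$ be the one-sided tubular shell of thickness $\tau$. For every $\beta>0$ we obtain in this way a domain isometric to $(\Sigma\times[0,1],\mathfrak g')$, where $\tau\leq1$ and
\[
(1-\beta)\mathfrak g_\tau\leq\mathfrak g'\leq(1+\beta)\mathfrak g_\tau .
\]
We mark by a prime the objects defined by $\mathfrak g'$, and we keep the spaces $X$ and $Y$. The third part of Theorem~\ref{thm:univ} follows from the next lemma and the remark after (\ref{eq:hom}).

\begin{lemma}
As $\beta\to0$, the differences between the data $A_c,B,\phi_i,z_i,e^{tA}P_s$ for $\mathfrak g'$ and for $\mathfrak g_\tau$ tend to zero in the norms of $\mathbf H(K)$, uniformly in $\tau$.
\end{lemma}
\textbf{Proof:}
Since $\delta$ is now fixed, we may use the norms of $L^1$ and $H^1$ defined by $\mathfrak g_\tau$. Clearly $\|B'-B\|=O(\beta)$. By the min-max principle the eigenvalues change by factors $1+O(\beta)$, so the splitting of the spectrum persists.

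Put $R=(1+\Lambda)^{-1}$. Comparing the quadratic forms, we get $\|R'-R\|_{L^2\to H^1}=O(\beta)$. Even reflections turn both Neumann problems into uniformly elliptic equations in divergence form on $\Sigma\times\R$. By the De Giorgi-Nash theorem \cite[Thm.~8.24]{GT}, $R$ and $R'$ are bounded from $L^2$ to a H\"older space, uniformly in $\tau$. Interpolation gives $\|R'-R\|_{L^2\to L^\infty}\to0$, and duality gives $\|R'-R\|_{L^1\to L^2}\to0$.

The operators $R$ and $R'$ are self-adjoint for uniformly equivalent inner products, with spectra in $[0,1]$. By polynomial approximation, $f(R')-f(R)\to0$ on $L^2$ for each continuous $f$. Hence
\[
\|R'f(R')R'-Rf(R)R\|_{L^1\to H^1}\to0 .
\]
The projections onto the zero and the critical eigenspaces, the product of the latter with $A$, and $e^{tA}P_s$ for $t>0$ are all of the form $Rf(R)R$. We take for $\phi_i'$ the projection of $\phi_i$ onto the new critical eigenspace. Finally, (\ref{eq:smooth}) holds for $A'$ with some constant independent of $\beta$ and $\tau$. So dominated convergence applies to the integral in $\mathbf H(K)$.
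\qed

\section{Extensive chaos in a chain of cells}\label{sec:chain}

Weak coupling alone does not prove Theorem~\ref{thm:ext}. Each cell has two neutral variables, its phase along the flow and its mean height. Differences of heights could grow until the coupling is no longer weak. We use two of the three symbols in Lemma~\ref{lem:disc} to keep both variables bounded. The third symbol produces the entropy.

\subsection{One cell}

Take a diffeomorphism of the sphere which, in a chart, acts on the rectangles $J_e\times[-2,2]$ by the first two formulas in (\ref{eq:model}). Let $(\M,V)$ be its suspension, with a smooth roof function between $11$ and $13$ that equals $12-e^1$ over $J_e\times[-2,2]$. Let $(u,s,\vartheta)$, $|\vartheta|\leq4$, be flow box coordinates around the section. Choose a smooth $g>0$ which equals $1$ for $|\vartheta|\leq4$, and whose integral over the first $12$ units of time is $12+e^2$ for all orbits starting with $u\in J_e$, $|s|\leq2$, $|\vartheta|\leq2$.

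Realize this target, with $r=1$ and small $\eta$, in a domain $\Omega\subset\R^3$. Let $T=12/a$. Let $\mathcal F_0$ be the time $T$ map, followed by subtraction of the constant $b_0T+12b_1/a$. Put $c=(\vartheta,az_0/b_1)$. By \textbf{R1} and \textbf{R3}, on the invariant manifold the map $\mathcal F_0$ is given by (\ref{eq:model}), up to an error which is $C^1$-small with $\eta$.

By \textbf{R2} the normal bundle has a $C^1$ inner product for which the linearization of $\mathcal F_0$ is a strict contraction. Trivialize this bundle isometrically over the flow box. We obtain $C^1$ coordinates $(u,s,c,v)$ on a part of $H^1(\Omega)$, in which the invariant manifold is $\{v=0\}$. Multiplying $v$ by a large constant, we make the derivative of $(u',s',c')$ with respect to $v$ as small as we wish. On a small ball $\|v\|\leq\rho$ the map $\mathcal F_0$ then satisfies the assumptions of Lemma~\ref{lem:disc} for $N=1$, and all inequalities hold with a uniform margin.

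\subsection{Coupling of the cells}

Choose a unit vector $\omega$ such that the height $x\cdot\omega$ has a unique maximum point $x^+$ and a unique minimum point $x^-$ on $\overline\Omega$. For small $\ell>0$ the cells are $\Omega+j(x^+-x^-+\ell\omega)$, $j=1,\dots,N$. Join the top of each cell to the bottom of the next one by a cylinder of radius $\ell$, with corners rounded on the scale $\ell$. This defines $\Omega_N$. We call the added pieces \emph{necks}. All constants below are independent of $N$ and $\ell$.

After magnification by $1/\ell$, a neighbourhood of a neck converges to a fixed smooth domain. The $L^6$ norm of a function and the $L^2$ norm of its gradient scale in the same way. So the Sobolev inequality $\|f\|_{L^6}\leq C\|f\|_{H^1}$ holds uniformly on $\Omega_N$.

Given functions on the cells, extend each of them to $\R^3$ by a fixed extension operator. On a neck, interpolate between the two neighbouring extensions by a cut-off function of the height. This defines an extension $\mathcal Eh$ to $\Omega_N$. By H\"older's inequality, on each neck
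\begin{equation}\label{eq:E}
\|\mathcal Eh\|_{H^1}\leq C\|h\|_{H^1},\qquad \|\mathcal Eh\|_{H^1}\leq C\ell^{1/2}\|h\|_{H^2},
\end{equation}
where the norms on the right are taken over the two neighbouring cells.

We write $\ell^\infty(H^1)$ for the maximum of the $H^1$ norms over all cells and necks, and similarly for $L^q$. The subscript $\ell$ marks operators on $\Omega_N$. The subscript $0$ marks operators which act on each cell separately and give zero on the necks.

\begin{lemma}\label{lem:couple}
Consider initial conditions on $\Omega_N$ in a bounded subset of $\ell^\infty(H^1)$, for which the uncoupled solutions are uniformly bounded in $H^1$ on $[0,T]$. For small $\ell$ the solutions on $\Omega_N$ exist and are bounded on $[0,T]$. As $\ell\to0$, the difference between the coupled and the uncoupled time $T$ maps tends to zero in $C^1$, in the norm $\ell^\infty(H^1)$, uniformly in $N$.
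\end{lemma}
\textbf{Proof:}
Let $R=(1+\Lambda)^{-1}$ and $f\in L^2(\Omega_N)$. On the cells, $R_0f$ is bounded in $H^2$. Put $w=R_\ell f-\mathcal ER_0f$. For every $\varphi\in H^1(\Omega_N)$,
\[
\int_{\Omega_N}(\nu\nabla w\cdot\nabla\varphi+w\varphi)=\int_{\rm necks}\bigl(f\varphi-\nu\nabla(\mathcal ER_0f)\cdot\nabla\varphi-(\mathcal ER_0f)\varphi\bigr).
\]
By (\ref{eq:E}) and the Sobolev inequality, the right-hand side is $O(\ell^{1/2})\|f\|_{L^2}\|\varphi\|_{H^1}$. So $R_\ell-R_0\to0$ as an operator from $L^2$ to piecewise $H^1$ functions. By polynomial approximation the same holds for $e^{tA_\ell}-e^{tA_0}$, locally uniformly in $t>0$.

Next we localize. Let $\psi$ be a function of the height with Lipschitz constant one, and put $\Lambda_\psi=e^\psi\Lambda e^{-\psi}$. Its form is a lower order perturbation of the form of $\Lambda$. So, outside a sector $|\arg(\zeta+C)|<\pi/8$, its resolvent is $O(|\zeta|^{-1/2})$ from $L^2$ to $H^1$ and $O(|\zeta|^{-1})$ on $H^1$. The Sobolev inequality gives Gaussian heat kernel bounds \cite[Section~3.2]{D}, and hence $(C'+\Lambda_\psi)^{-1}$ is bounded from $L^1$ to $L^2$ for large $C'$. The Dunford integral of $e^{t(\zeta-\zeta^2)}$ now shows that, for $t\leq T$, the operator $e^\psi e^{tA}e^{-\psi}$ is bounded on $H^1$ and is $O(t^{-3/4})$ from $L^1$ to $H^1$.

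Thus the parts of $e^{tA_\ell}$ which map one cell to another decay exponentially with their distance. Summing over the cells, we obtain
\begin{gather*}
\|e^{tA_\ell}\|_{\ell^\infty(H^1)\to\ell^\infty(H^1)}\leq C,\qquad
\|e^{tA_\ell}\|_{\ell^\infty(L^1)\to\ell^\infty(H^1)}\leq Ct^{-3/4},\\
\|e^{tA_\ell}-e^{tA_0}\|_{\ell^\infty(L^2)\to\ell^\infty(H^1)}\to0\quad\text{for }t>0 .
\end{gather*}
In particular, the coupled solutions $h^\ell$ exist and are bounded on a uniform initial time interval.

For $t>0$ the uncoupled solution $h^0$ is bounded in $H^2$ on each cell, so $B(h^0,h^0)$ is bounded in $\ell^\infty(L^2)$. As long as $h^\ell$ stays bounded, Duhamel's formula gives
\[
\|h^\ell(t)-h^0(t)\|\leq a_\ell(t)+C\int_0^t(t-t')^{-3/4}\|h^\ell(t')-h^0(t')\|\,dt' .
\]
Here $a_\ell$ is bounded, and by dominated convergence it tends to zero locally uniformly in $t>0$. The singular Gronwall inequality \cite[Section~7.1]{He} shows that $h^\ell$ stays bounded up to time $T$ and that $h^\ell(T)-h^0(T)\to0$. The same argument applies to the variational equation, because its uncoupled solutions are also bounded in $H^2$ for $t>0$.
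\qed

\subsection{Proof of Theorem~\ref{thm:ext}}

Describe $h\in H^1(\Omega_N)$ by the coordinates $(u_j,s_j,c_j,v_j)$ of its restrictions to the cells, and by the functions $w_j=h-\mathcal Eh$ on the necks. We include $w_j$ in $v_j$. Let $\mathcal F$ be the time $T$ map on $\Omega_N$, followed by subtraction of the same constant as in $\mathcal F_0$.

By Lemma~\ref{lem:couple}, the cell components of $\mathcal F$ are $C^1$-close to $\mathcal F_0$. By the same lemma and (\ref{eq:E}), the neck components are $C^1$-small. So we can fix $\ell$, independently of $N$, such that $\mathcal F$ satisfies the assumptions of Lemma~\ref{lem:disc}.

The orbits provided by that lemma are bounded modulo constants. By parabolic smoothing, the closure of their union over $t\geq T$ is a compact forward invariant set. The intervals $J_e$ are at a positive distance from each other. Hence this set contains $2^{Nm}$ orbits which are uniformly separated during $m$ iterates of $\mathcal F$, for every $m$. Its topological entropy is at least $N\log2/T$ in the time of (\ref{eq:abs}).
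\qed

\appendix
\section{Explicit formulas}

Throughout the appendix $|k_i|=1$ for all $i\in I$, so $\mu=0$. For $k\notin\{0,\pm k_i\}$, equation (\ref{eq:hom}) reads
\begin{equation}\label{eq:homk}
|k|^2(|k|^2-1)\,h_k=-\sum_{k'+k''=k}(k'\cdot k'')\,h_{k'}h_{k''}-Dh_k\cdot F .
\end{equation}

\subsection{Cubic coefficients}

Since $\RR$ has no short elements, $F_i$ has no quadratic terms for $i\in I$, and the frequencies $2k_i$ and $k_i\pm k_j$ are distinct and not critical. With $c=k_i\cdot k_j$, to second order
\[
h_{2k_i}=-\frac{z_i^2}{12},\qquad h_{k_i\pm k_j}=\mp\frac{c\,z_iz_j}{(1\pm c)(1\pm2c)} .
\]
Their contributions to $\dot z_i$ are $4h_{2k_i}z_i$ and $2(1\pm c)h_{k_i\pm k_j}z_j$. Hence
\begin{equation}\label{eq:Q}
Q_{ii}=-\frac13,\qquad Q_{ij}=-\frac{2c}{1+2c}+\frac{2c}{1-2c}=\frac{8c^2}{1-4c^2}.
\end{equation}

\subsection{Coefficients of a cycle}

Fix a cycle $\gamma$, and put $k_{\mathcal A}=\sum_{i\in\mathcal A}k_i$ for $\mathcal A\subset\gamma$. The only relations supported in $\gamma$ are the multiples of $m_\gamma$. So the only way to write $k_a$ as a signed sum of the other vectors of $\gamma$ is to take all signs negative. For $2\leq|\mathcal A|\leq M$ the frequency $k_{\mathcal A}$ is neither zero nor critical. By (\ref{eq:rule}), the $F_i$ contain no square-free monomials of degree between $2$ and $M$. Thus the last term in (\ref{eq:homk}) does not contribute to the coefficient of $\prod_{i\in\mathcal A}z_i$ in $h_{-k_{\mathcal A}}$.

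Iteration of (\ref{eq:homk}) therefore gives a sum over the trivalent trees $\mathfrak t$ with set of leaves $\gamma$. An edge $\epsilon$ splits $\gamma$ into a set $\mathcal A$ and its complement, and we put $s_\epsilon=|k_{\mathcal A}|^2$. At a trivalent vertex, let $s$ be the value on the edge which leads towards the leaf $a$, and let $s',s''$ be the values on the other two edges. Since $-2k'\cdot k''=s'+s''-s$, we get
\begin{equation}\label{eq:tree}
C_a^\gamma=\sum_{\mathfrak t}\ \prod_{\text{vertices}}(s'+s''-s)\prod_{\text{inner edges}}\frac1{s_\epsilon(s_\epsilon-1)} .
\end{equation}
This is a rational function of the restriction of $G$ to the span of $\gamma$. We now consider it for all symmetric forms, not only for positive ones.

\section{Why are the couplings not reciprocal?}

\begin{lemma}\label{lem:det}
Let $M\geq3$, and let $\gamma,\gamma'$ be the cycles of a pair $\{a,b\}$. The rational function $C_a^\gamma C_b^{\gamma'}-C_b^\gamma C_a^{\gamma'}$ does not vanish identically on $\mathcal G$.
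\end{lemma}
\textbf{Proof:}
Enumerate the vectors of $\gamma$ as $v_1,\dots,v_m$, $m=M+2$, with $v_1=k_b$ and $v_3=k_a$. The partial sums $q_l=v_1+\dots+v_l$, $1\leq l\leq m-1$, form a basis of their span. Define a form on this span by
\[
|v_l|^2=1\quad(1\leq l\leq m),\qquad |q_l|^2=t\quad(2\leq l\leq m-2).
\]
These conditions determine the products $q_l\cdot q_l$ and $q_l\cdot q_{l+1}$. The remaining entries of the Gram matrix are free.

A sum of distinct vectors from $v_1,\dots,v_{m-1}$ is an alternating sum of some of the $q_l$. Its square depends on the free entries, unless it is one of the $q_l$ or $v_l$. So we can fix the free entries in such a way that, at $t=0$, the only values $s_\epsilon$ equal to $0$ or $1$ on inner edges of any tree are $|q_2|^2,\dots,|q_{m-2}|^2$.

Exactly one tree has all these $m-3$ splittings. It is the caterpillar with the leaves $v_1,v_2$ at one end and $v_{m-1},v_m$ at the other. Hence, as $t\to0$, the product of $(-t)^{m-3}$ and (\ref{eq:tree}) tends to the product of the vertex factors of this tree at $t=0$.
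\begin{itemize}
\item For the root $v_1$, the vertex next to the root has the factor $1+0-1=0$.
\item For the root $v_3$, the vertex next to the root has the factor $0+0-1=-1$. The two end vertices have the factor $1+1-0=2$, and all other vertices have the factor $1+0-0=1$.
\end{itemize}
So the limit is $0$ for $C_b^\gamma$ and $-4$ for $C_a^\gamma$. Fix a small $t\neq0$ with $(C_a^\gamma)^2\neq(C_b^\gamma)^2$.

On the span of $\gamma'$ take the same form with $k_a$ and $k_b$ interchanged. The two forms agree on the span of $k_a$ and $k_b$, and they extend to an element of $\mathcal G$. Indeed, in the basis of $\Gamma$ from Section~\ref{sec:tori}, give all remaining basis vectors unit length. In every other cycle, adjust one product between two of its pumps so that the omitted pump has unit length too. For this form the determinant equals $(C_a^\gamma)^2-(C_b^\gamma)^2\neq0$.
\qed

\end{document}
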